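\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\A{\mathbb A}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\Z{\mathbb Z}
\def\cO{\mathcal O}

\begin{document}

\title[Escape of mass over function fields]{On the Escape of Mass for Hecke Eigenforms over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split semisimple group over the function field of a curve of genus $g$. We consider cuspidal Hecke eigenforms on $G$ whose Satake parameters are of Arthur type, a class that includes all globally generic forms on adjoint simple groups. We prove that the $L^2$-mass of such a form decays exponentially in the instability of the underlying $G$-bundle. The decay begins at a point that is logarithmic in $g$ and in the number of ramified places, and does not depend on the depth of the ramification. This rules out escape of mass for these forms, in every rank and for every root system.
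\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be the function field of a smooth, projective, geometrically connected curve of genus $g$ over $\F_q$, and let $\A$ be its ring of ad\`eles. Let $G\neq 1$ be a split connected semisimple group over $\F_q$. We write $X=G(F)\backslash G(\A)$, $K_v=G(\cO_v)$ and $K=\prod_v K_v$, so that $X/K$ is the set of $G$-bundles on the curve. Given a finite set of places $S$, an \emph{eigenform outside $S$} is a cusp form $\phi$ on $X$ of $L^2$-norm one which, for each $v\notin S$, is $K_v$-invariant and is an eigenfunction of the spherical Hecke algebra. No condition is imposed at the places in $S$.

The space $X$ has finite volume but is not compact, which leads to the following problem.

\begin{question}\label{q}
Fix $F$, $G$ and $S$, and let $(\phi_i)$ be a sequence of eigenforms outside $S$. Is every weak-$*$ limit of the measures $|\phi_i|^2dx$ a probability measure?
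\end{question}

This is the function field case of the problem of \emph{escape of mass}, with $S$ in the role of the archimedean places. The problem arose in Lindenstrauss's work on quantum unique ergodicity~\cite{Li06}, and Soundararajan~\cite{So10} solved it for the modular surface. His method was extended to Hilbert modular varieties by Zaman~\cite{Za12}, and to a hyperbolic $4$-manifold by de~Faveri and Shem-Tov~\cite{FS24}. For general hyperbolic surfaces of finite area, see Cohen, Li and Tao~\cite{CLT26}. All of these spaces have cusps of rank one. Silberman and Venkatesh~\cite{SV16} point out the same obstruction in higher rank.

We will answer Question~\ref{q} for generic forms on adjoint simple groups, and for every $G$ whenever the forms satisfy the Arthur--Ramanujan conjecture. The answer comes from an estimate that is also uniform in the curve.

To state it, fix a Borel subgroup $B=TU$, with simple roots $\Delta$ and fundamental weights $\omega_\alpha$. Let $\rho^\vee$ be half the sum of the positive coroots, and put $\rho_\alpha=\langle\omega_\alpha,\rho^\vee\rangle$. If $x=utk$ is an Iwasawa decomposition in $G(\A)$, define $H(x)\in X_*(T)$ by $q^{\langle\chi,H(x)\rangle}=|\chi(t)|$ for all $\chi\in X^*(T)$. Set
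\begin{align*}
h_\alpha(x)=\frac{\langle\omega_\alpha,H(x)\rangle}{\rho_\alpha},\qquad
\iota(x)=\max\Big(0,\ \max_{\alpha\in\Delta}\ \max_{\gamma\in G(F)}h_\alpha(\gamma x)\Big).
\end{align*}
We call $\iota(x)$ the \emph{instability} of $x$. It vanishes on semistable bundles, and elsewhere it is the largest normalised degree of a reduction to a maximal parabolic subgroup. For example, if $G={\rm PGL}_2$ and $x$ comes from an unstable vector bundle $E$, then $\iota(x)$ is the maximum of $2\deg L-\deg E$ over line subbundles $L\subset E$.

At a place $v\notin S$, an eigenform generates an irreducible unramified representation $\pi_v$ of $G(F_v)$. Let $s_v\in\widehat G(\C)$ be its Satake parameter, and let $q_v=q^{\deg v}$. We say that $\pi_v$ is of \emph{Arthur type} if
\begin{align}\label{arthur}
s_v=k\cdot\psi\big({\rm diag}(q_v^{1/2},q_v^{-1/2})\big)
\end{align}
for some algebraic homomorphism $\psi:{\rm SL}_2(\C)\to\widehat G(\C)$ and some element $k$ of a compact subgroup of the centraliser of $\psi$. The tempered representations are those for which $\psi$ is trivial.

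\begin{theorem}\label{main}
There are constants $C,\eta>0$, depending only on the root datum of $G$, with the following property. Let $\phi$ be an eigenform outside $S$, and assume one of the following:
\begin{enumerate}
\item[(i)] $G$ is adjoint and simple, and $\phi$ lies in a cuspidal automorphic representation that has a generic unramified local component;
\item[(ii)] $\pi_v$ is of Arthur type for all $v\notin S$.
\end{enumerate}
Put $u_1=C\big(1+\log_q(1+g+|S|)\big)$. Then, for all $t\geq0$,
\begin{align*}
\int_{\iota(x)\geq u_1+t}|\phi(x)|^2\,dx\leq q^{-\eta t}.
\end{align*}
\end{theorem}

\begin{corollary}\label{cor}
Question~\ref{q} has a positive answer for sequences of eigenforms satisfying {\rm (i)} or {\rm (ii)}.
\end{corollary}

\begin{remark}
Condition (i) holds for every cuspidal representation of ${\rm PGL}_n$, and for every globally generic cuspidal representation of an adjoint simple group, exceptional groups included.

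The Arthur--Ramanujan conjecture (see~\cite{Cl07}) predicts that (ii) always holds. Versions of it over function fields are formulated in~\cite{GLR26} and proved in~\cite{AR26,OA26}. From that work we use only the generic case, quoted in Section~\ref{s4}. For other forms we keep (ii) as a hypothesis, and our argument does not answer Question~\ref{q} without it.
\end{remark}

\begin{remark}
Harder~\cite{Ha74} proved that cusp forms on $X$ have compact support. The resulting bound for the instability on the support is linear in the genus and in the degree of the level. In Theorem~\ref{main}, the genus enters through its logarithm and the multiplicities in the level do not enter at all. For instance, an everywhere unramified eigenform as in the theorem has almost all of its mass on bundles of instability $O(\log g)$ as $g\to\infty$. We do not know whether this logarithm can be removed.
\end{remark}

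Only one local property of $\pi_v$ is needed. Let $I_v\subset K_v$ be the Iwahori subgroup attached to $B$, let $\varpi_v$ be a uniformiser, and let $\delta$ be the modulus character of $B(F_v)$. For a dominant cocharacter $\lambda$, define an operator on $\pi_v^{I_v}$ by
\begin{align*}
\Theta_\lambda=\delta(\lambda(\varpi_v))^{-1/2}\int_{I_v}\pi_v\big(k\lambda(\varpi_v)\big)\,dk .
\end{align*}
Here and below, integrals over compact groups use probability Haar measure. We call $\pi_v$ \emph{anti-tempered} if every eigenvalue of every $\Theta_\lambda$ has absolute value at least one. We will deduce Theorem~\ref{main} from the next result.

\begin{theorem}\label{tech}
There are constants $C_0,\eta>0$, depending only on the root datum of $G$, with the following property. Let $\phi$ be an eigenform outside $S$, and let $d_0\geq1$. Suppose that for each integer $d\geq d_0$ there are at least $q^{d/2}$ places $v\notin S$ of degree $d$ at which $\pi_v$ is anti-tempered. Then, for all $t\geq0$,
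\begin{align*}
\int_{\iota(x)\geq C_0d_0+t}|\phi(x)|^2\,dx\leq q^{-\eta t}.
\end{align*}
\end{theorem}

The proof uses no Fourier expansion. Each anti-tempered place gives a linear relation, with bounded coefficients, between the restrictions of $\phi$ to different heights in a cusp. Averaged over many places, the operators in these relations almost commute with their adjoints. This prevents the mass at one height from dominating the suitably rescaled masses on both sides of it, whereas slow decay would produce such a height.

The use of many places of the same size together with an extremal height goes back to~\cite{So10}. Relations along powers of a single prime appear in~\cite{FS24}. The convex weight with which we select the height is modelled on decay estimates for Schr\"odinger operators, as in~\cite{FH82}.

Section~\ref{s2} contains the proof of Theorem~\ref{tech}. Section~\ref{s3} shows that representations of Arthur type are anti-tempered. Theorem~\ref{main} and Corollary~\ref{cor} are deduced in Section~\ref{s4}.

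\section{Proof of Theorem~\ref{tech}}\label{s2}

All constants in this section depend only on the root datum. Let $W$ be the Weyl group and put $D=|W|$.

\subsection{Reduction theory}
Let $P_\alpha=M_\alpha N_\alpha$ be the standard maximal parabolic subgroup attached to $\alpha\in\Delta$. Choose $n\geq1$ with $n\omega_\alpha\in X^*(T)$ for all $\alpha$. Let $E_\alpha$ be the irreducible representation of $G$ over $\F_q$ of highest weight $n\omega_\alpha$, and let $e_\alpha$ be a highest weight vector. A basis of weight vectors over $\F_q$ defines a $K_v$-invariant maximum norm on each $E_\alpha(F_v)$. Writing $\|\cdot\|$ for the product of these norms, we have
\begin{align}\label{norm}
\|x^{-1}e_\alpha\|=q^{-n\rho_\alpha h_\alpha(x)}.
\end{align}
Since $P_\alpha$ preserves the line through $e_\alpha$, the function $h_\alpha$ is left $P_\alpha(F)$-invariant and is additive on $P_\alpha(\A)$. The functions $h_\alpha$ take values in $n_0^{-1}\Z$ for some constant integer $n_0\geq1$. Non-zero vectors of $E_\alpha(F)$ have norm at least one, so $h_\alpha(\gamma x)$ is bounded above as $\gamma$ varies. Thus the maximum defining $\iota$ exists. The function $\iota$ is right $K$-invariant, and hence bounded on compact subsets of $X$.

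It is important that the constant in the following lemma does not involve the genus.

\begin{lemma}\label{unique}
There is a constant $\kappa\in(0,1/2)$ such that, if $\iota(x)>0$ and $\alpha\in\Delta$, then at most one coset $P_\alpha(F)\gamma$ satisfies $h_\alpha(\gamma x)\geq(1-\kappa)\iota(x)$.
\end{lemma}

\begin{proof}
Suppose there are two. After translating $x$, they are $P_\alpha(F)$ and $P_\alpha(F)wp$, where $p\in P_\alpha(F)$ and $w\in G(\F_q)$ represents an element of $W$ outside the Weyl group of $M_\alpha$. Write
\begin{align*}
\mu=w^{-1}\omega_\alpha=\sum_{\beta\in\Delta}m_\beta\,\omega_\beta .
\end{align*}
We may multiply $w$ on the right by an element of the Weyl group of $M_\alpha$, adjusting $p$ accordingly, and so arrange that $m_\beta\geq0$ for $\beta\neq\alpha$. As $\omega_\alpha-\mu$ is a non-zero sum of positive roots, $\sum_\beta m_\beta\rho_\beta=\langle\mu,\rho^\vee\rangle\leq\rho_\alpha-1$.

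Put $y=px=utk$. The vector $w^{-1}e_\alpha$ has weight $n\mu$, and applying $u^{-1}$ does not change the component of that weight. Therefore $\|y^{-1}w^{-1}e_\alpha\|\geq q^{-n\langle\mu,H(y)\rangle}$, and~\eqref{norm} gives
\begin{align*}
\rho_\alpha h_\alpha(wy)\leq\sum_{\beta}m_\beta\rho_\beta h_\beta(y).
\end{align*}
We know that $h_\beta(y)\leq\iota(x)$ for all $\beta$, and that $h_\alpha(y)$ and $h_\alpha(wy)$ are at least $(1-\kappa)\iota(x)$. Dividing by $\iota(x)$, we find
\begin{align*}
(1-\kappa)\rho_\alpha\leq\rho_\alpha-1+\kappa|m_\alpha|\rho_\alpha .
\end{align*}
There are finitely many possibilities for $\alpha$ and $m_\alpha$, so this is impossible when $\kappa$ is small enough.
\end{proof}

For each $\alpha$, choose a positive multiple $\lambda_\alpha\in X_*(T)$ of the corresponding fundamental coweight, in such a way that $b=\langle\omega_\alpha,\lambda_\alpha\rangle/\rho_\alpha$ is a positive integer independent of $\alpha$. By~\eqref{norm} there is a constant $C_1$ such that
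\begin{align}\label{lip}
\big|\iota\big(xk\lambda_\alpha(\varpi_v)^j\big)-\iota(x)\big|\leq C_1\deg v
\end{align}
for all $x\in X$, $k\in K_v$ and $0\leq j\leq D$.

\subsection{Hecke relations in a cusp}\label{ops}
Fix $\alpha$ and write $P=MN$ for $P_\alpha$. Let $\Sigma$ be a non-empty set of places outside $S$, all of the same degree $d$, at which $\pi_v$ is anti-tempered. Put
\begin{align*}
Y=P(F)\Big\backslash\Big(\prod_{v\in\Sigma}P(F_v)\times G(\A^\Sigma)\Big),
\end{align*}
with the measure induced by left Haar measure. The Iwasawa decomposition at the places of $\Sigma$ gives an isometric identification
\begin{align*}
\mathcal H:=L^2\big(P(F)\backslash G(\A)\big)^{\prod_{v\in\Sigma}K_v}=L^2(Y)^{\prod_{v\in\Sigma}P(\cO_v)}.
\end{align*}

For $v\in\Sigma$, the group $P(F_v)$ acts unitarily on $L^2(Y)$ by $(\sigma(p)f)(y)=\delta_P(p)^{-1/2}f(yp)$, where $\delta_P$ is the modulus character of $P(F_v)$. The element $a_v=\lambda_\alpha(\varpi_v)$ is central in $M(F_v)$, and $a_vN(\cO_v)a_v^{-1}\subset N(\cO_v)$. Hence $\delta_P(a_v)=\delta(a_v)$, and $\sigma(a_v^{-1})$ is an isometry of $\mathcal H$ into itself. Let $V_v$ be its adjoint on $\mathcal H$. Then $\|V_v\|\leq1$ and
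\begin{align}\label{V}
(V_v^jf)(y)=\delta(a_v)^{-j/2}\int_{N(\cO_v)}f(y\nu a_v^j)\,d\nu\qquad(y\in Y).
\end{align}
If $v\neq v'$, then $V_v$ commutes with both $V_{v'}$ and $V_{v'}^*$. With $\ell=bd$, the points that occur in~\eqref{V} satisfy
\begin{align}\label{shift}
h_\alpha(y\nu a_v^j)=h_\alpha(y)-j\ell .
\end{align}

The pullback of $\phi$ to $Y$ need not be square-integrable, but~\eqref{V} still makes sense for it. By the Iwahori factorisation of $I_v$ with respect to $P$, the function $V_v^j\phi$ is the pullback of $\Theta_{\lambda_\alpha}^j\phi$. The space $\pi_v^{I_v}$ has dimension at most $D$~\cite{Ca80}. If $z_1,z_2,\dots$ are the eigenvalues of $\Theta_{\lambda_\alpha}$, with multiplicity, then $\prod_i(1-z_i^{-1}\Theta_{\lambda_\alpha})=0$. Since $|z_i|\geq1$, we obtain a pointwise identity on $Y$ of the form
\begin{align*}
\sum_{j=0}^Dc_j(v)V_v^j\phi=0,\qquad c_0(v)=1,\quad |c_j(v)|\leq\binom Dj .
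\end{align*}
Averaging over $\Sigma$ gives
\begin{align}\label{rel}
\sum_{j=0}^DA_j\phi=0,\qquad\text{where}\quad A_j=\frac1{|\Sigma|}\sum_{v\in\Sigma}c_j(v)V_v^j .
\end{align}
The operators $A_j$ on $\mathcal H$ commute with one another, and $A_0=1$. When the commutator $[A_i^*,A_j]$ is expanded as a sum over pairs of places, only the diagonal pairs contribute. Consequently
\begin{align}\label{comm}
\|A_j\|\leq\binom Dj,\qquad \big\|[A_i^*,A_j]\big\|\leq\frac{2\cdot4^D}{|\Sigma|}.
\end{align}

\subsection{An inequality for almost normal operators}

\begin{lemma}\label{hilbert}
Let $B_0=1,B_1,\dots,B_D$ be commuting operators on a Hilbert space. Suppose that $\|B_j\|\leq\beta$ and $\|[B_i^*,B_j]\|\leq\theta$ for all $i,j$, where $(D+2)\theta\beta^2\leq1$. Then any vectors $f_{-D},\dots,f_D$ satisfy
\begin{align*}
\|f_0\|\leq\sum_{k=0}^D\Big\|\sum_{j=0}^DB_jf_{k-j}\Big\|+2D(D+1)\max_{k\neq0}\|f_k\| .
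\end{align*}
\end{lemma}

\begin{proof}
Let $\Lambda=\sum_jB_j^*B_j\geq1$. From $B_k^*B_k\leq\Lambda$ and $B_kB_k^*\leq(1+\theta)\Lambda$ we get
\begin{align*}
\|\Lambda^{-1}B_k^*\|\leq1,\qquad\|\Lambda^{-1/2}B_k\|^2\leq1+\theta .
\end{align*}
Because the $B_j$ commute, $[\Lambda,B_k]=\sum_i[B_i^*,B_k]B_i$, which has norm at most $(D+1)\theta\beta$. Now
\begin{align*}
B_j^*B_k\Lambda^{-1}=B_j^*\Lambda^{-1}B_k+B_j^*\Lambda^{-1}[\Lambda,B_k]\Lambda^{-1}.
\end{align*}
Taking adjoints, and noting that $\beta\geq1$, we see that
\begin{align*}
\|\Lambda^{-1}B_k^*B_j\|\leq1+\theta+(D+1)\theta\beta^2\leq2 .
\end{align*}
Put $R_k=\sum_jB_jf_{k-j}$. Then
\begin{align*}
f_0=\sum_{k=0}^D\Lambda^{-1}B_k^*B_kf_0
=\sum_{k=0}^D\Lambda^{-1}B_k^*\Big(R_k-\sum_{j\neq k}B_jf_{k-j}\Big),
\end{align*}
and the triangle inequality finishes the proof.
\end{proof}

\subsection{The extremal height}
We fix constants in the following order:
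\begin{align*}
\eta=\frac1{16Db},\quad\tau=\frac{\kappa}{16(Db+C_1)},\quad
\varepsilon=\frac1{2(D+1)(2D+1)},\quad c=\frac{1-2^{-\eta/n_0}}{|\Delta|}.
\end{align*}
Next choose $L>0$ with $\exp(-Lb^2\tau^2/16)\leq c\varepsilon^2$. Finally, put $u_0=C_0d_0/2$, where $C_0$ is sufficiently large in terms of the preceding constants.

For real $u\geq u_0$, define
\begin{align*}
m(u)=\int_{\iota(x)\geq u}|\phi(x)|^2\,dx,\qquad w(u)=q^{2\eta u}u^{-L}.
\end{align*}
We may assume that $u_0\geq L/(\eta\log2)$, so that
\begin{align}\label{growth}
w(u'')\geq q^{\eta(u''-u')}w(u')\qquad(u''\geq u'\geq u_0).
\end{align}
If $m(u_0)=0$ there is nothing to prove. Otherwise, since $\phi$ has compact support~\cite{Ha74}, the function $mw$ attains a positive maximum at some point $u\in n_0^{-1}\Z$ with $u\geq u_0$. Thus
\begin{align}\label{max}
m(u')\leq m(u)\,\frac{w(u)}{w(u')}\qquad(u'\geq u_0).
\end{align}
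If $u\leq2u_0$, then~\eqref{growth} and~\eqref{max} give $m(2u_0+t)\leq q^{-\eta t}$, as required. We assume from now on that $u>2u_0$ and derive a contradiction.

Let $d=\lfloor\tau u\rfloor$ and $\ell=bd$. For large $C_0$ we have $d\geq\tau u/2\geq d_0$, so we can take a set $\Sigma$ as in Subsection~\ref{ops} with $|\Sigma|\geq q^{d/2}$. The choice of $\tau$ ensures that
\begin{align}\label{small}
D\ell+C_1d\leq\kappa u/16 .
\end{align}
For $\alpha\in\Delta$ and $|k|\leq D$, consider the set
\begin{align*}
Y_k=\big\{y\in P_\alpha(F)\backslash G(\A)\ \big|\ h_\alpha(y)=u+k\ell,\ \ \iota(y)\leq(1+\kappa/2)u\big\}.
\end{align*}
Its points satisfy $h_\alpha(y)\geq(1-\kappa)\iota(y)>0$. By Lemma~\ref{unique}, the projection $Y_k\to X$ is injective, and its image lies in $\{\iota\geq u+k\ell\}$. So $\phi_k=\phi\cdot1_{Y_k}$ belongs to $\mathcal H$, and $\|\phi_k\|^2\leq m(u+k\ell)$.

As $\alpha$ varies, the images of the sets $Y_0$ cover $\{\iota=u\}$. Also $m(u+1/n_0)\leq2^{-\eta/n_0}m(u)$, by~\eqref{growth} and~\eqref{max}. We may therefore fix $\alpha$ so that
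\begin{align}\label{lower}
\|\phi_0\|^2\geq c\,m(u).
\end{align}

Put $\xi=\ell/u$, so that $b\tau/2\leq\xi\leq b\tau$, and define $r>0$ by $r^2=q^{2\eta\ell}e^{-L\xi}$. Since $u\geq L/(\eta\log2)$, we have
\begin{align*}
1\leq r\leq q^{\eta\ell}=q^{d/(16D)}.
\end{align*}
We will apply Lemma~\ref{hilbert} to $B_j=r^jA_j$ and $f_k=r^k\phi_k$. By~\eqref{comm} we can take $\beta=(2r)^D$ and $\theta=2\beta^2/|\Sigma|$. Then
\begin{align*}
(D+2)\theta\beta^2\leq2(D+2)2^{4D}q^{-d/4}\leq1
\end{align*}
for large $C_0$, so the lemma applies. It remains to estimate the two terms in its conclusion.

First let $0<|k|\leq D$. By~\eqref{small}, we have $u+k\ell\geq u_0$ and $|k\xi|\leq1/2$. Using~\eqref{max} and the inequality $\log(1+y)\leq y-y^2/4$, valid for $|y|\leq1/2$, we obtain
\begin{align*}
\|f_k\|^2\leq r^{2k}q^{-2\eta k\ell}(1+k\xi)^L\,m(u)\leq e^{-L\xi^2/4}\,m(u)\leq c\varepsilon^2m(u).
\end{align*}
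Hence $\|f_k\|\leq\varepsilon\|f_0\|$, by~\eqref{lower}.

Next let $0\leq k\leq D$. We have $\sum_jB_jf_{k-j}=r^k\mathcal E_k$, where $\mathcal E_k=\sum_jA_j\phi_{k-j}$. By~\eqref{shift}, the function $\mathcal E_k$ is supported on the set where $h_\alpha=u+k\ell$. Let $y\in Y$ be a point of that set.

If $\iota(y)\leq(1+\kappa/2)u-C_1d$, then~\eqref{lip} shows that all the points $y\nu a_v^j$ in~\eqref{V} have instability at most $(1+\kappa/2)u$. At these points $\phi_{k-j}$ agrees with $\phi$, and so $\mathcal E_k(y)=0$ by~\eqref{rel}. In the opposite case, \eqref{lip} and~\eqref{small} show that all these points have instability at least $(1+\kappa/4)u$.

Let $\phi_i'$ be the restriction of $\phi_i$ to $\{\iota\geq(1+\kappa/4)u\}$. We have just shown that $|\mathcal E_k|\leq|\sum_jA_j\phi'_{k-j}|$ pointwise. The injectivity of $Y_i\to X$, together with~\eqref{comm}, \eqref{growth} and~\eqref{max}, now gives
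\begin{align*}
\|\mathcal E_k\|\leq2^D\,m\big((1+\kappa/4)u\big)^{1/2}\leq2^Dq^{-\eta\kappa u/8}\,m(u)^{1/2}.
\end{align*}
On the other hand, $r^k\leq q^{\eta D\ell}\leq q^{\eta\kappa u/16}$. It follows from~\eqref{lower} that $r^k\|\mathcal E_k\|\leq\varepsilon\|f_0\|$ when $C_0$ is large.

Lemma~\ref{hilbert} therefore yields
\begin{align*}
\|f_0\|\leq(D+1)(2D+1)\,\varepsilon\,\|f_0\|=\tfrac12\|f_0\|,
\end{align*}
which contradicts~\eqref{lower}. This proves Theorem~\ref{tech}.\qed

\section{Representations of Arthur type}\label{s3}

The lemma below is known. It amounts to the fact that the Iwahori--Matsumoto dual of a spherical representation of Arthur type is tempered; see~\cite{KL87,BM89}. We include a direct proof in our normalisation. It uses the Koszul complex of a nilpotent vector field on the flag variety, a device that appears in a related form in~\cite{KO22}.

\begin{lemma}\label{local}
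An irreducible unramified unitary representation $\pi_v$ of Arthur type is anti-tempered.
\end{lemma}

\begin{proof}
Let $\phi$ be a spherical unit vector, and take $s=s_v$ in the dual torus. Macdonald's formula~\cite[Theorem 4.2]{Ca80} states that, for dominant $\mu$, the matrix coefficient $\langle\Theta_\mu\phi,\phi\rangle$ equals a positive constant, independent of $\mu$, times
\begin{align*}
\Phi(\mu)=\Bigg(\sum_{w\in W}w\Big(e^\mu\prod_{\gamma>0}\frac{1-q_v^{-1}e^{-\gamma}}{1-e^{-\gamma}}\Big)\Bigg)(s).
\end{align*}
Here $\gamma$ runs over the positive roots of $\widehat G$, and the sum is a regular function on the dual torus. (Replacing $s$ by $s^{-1}$ preserves~\eqref{arthur}, so the convention for Satake parameters is immaterial.)

Let $\mathcal B$ be the flag variety of $\widehat G(\C)$. Let $\mathcal L_\mu$ be the equivariant line bundle on $\mathcal B$ whose space of sections is the irreducible representation $\mathcal V_\mu$ of highest weight $\mu$. For an $s$-equivariant coherent sheaf $\mathcal F$, write
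\begin{align*}
\chi_s(\mathcal F)=\sum_i(-1)^i\,{\rm tr}\big(s,H^i(\mathcal B,\mathcal F)\big).
\end{align*}
The holomorphic Lefschetz formula gives
\begin{align*}
\Phi(\mu)=\sum_i(-q_v^{-1})^i\,\chi_s(\Omega^i_{\mathcal B}\otimes\mathcal L_\mu)
\end{align*}
when $s$ is regular, and hence for all $s$ by continuity.

Let $(e,h,f)$ be the $\mathfrak{sl}_2$-triple given by $\psi$ in~\eqref{arthur}, so that ${\rm Ad}(s)f=q_v^{-1}f$. Twist the action of $s$ on $\Omega^i_{\mathcal B}$ by $q_v^{-i}$. Contraction with the vector field defined by $f$ then makes $\Omega^\bullet_{\mathcal B}$ into an $s$-equivariant complex, which is exact away from the zero set $Z$ of that vector field. Its homology sheaves $\mathcal F_i$ are supported on $Z$, and
\begin{align}\label{euler}
\Phi(\mu)=\sum_i(-1)^i\chi_s(\mathcal F_i\otimes\mathcal L_\mu).
\end{align}

Fix a dominant $\lambda$. The sections of $\mathcal L_\lambda$ have no common zero on $\mathcal B$. Those in $f\mathcal V_\lambda$ vanish on $Z$, because a nilpotent operator annihilates every line that it preserves in $\mathcal V_\lambda^*$. Since $\mathcal V_\lambda=\ker e\oplus f\mathcal V_\lambda$, the sections in $\ker e$ have no common zero on $Z$.

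Choose a basis of $\ker e$ consisting of eigenvectors of $s$, with eigenvalues $z_1,\dots,z_p$. The weights of $h$ on $\ker e$ are non-negative, so $|z_j|\geq1$ by~\eqref{arthur}. The Koszul complex of these $p$ sections is locally split exact near $Z$. It therefore becomes exact on tensoring with $\mathcal F_i\otimes\mathcal L_{\mu+p\lambda}$, for any dominant $\mu$. Write
\begin{align*}
Q(z)=\prod_{j=1}^p(z-z_j)=\sum_{j=0}^pQ_jz^j .
\end{align*}
Applying $\chi_s$ to these exact complexes and using~\eqref{euler}, we find that $\sum_jQ_j\Phi(\mu+j\lambda)=0$. As $\Theta_{\mu+\lambda}=\Theta_\mu\Theta_\lambda$, this says that
\begin{align}\label{vanish}
\langle\Theta_\mu Q(\Theta_\lambda)\phi,\phi\rangle=0\qquad\text{for all dominant }\mu .
\end{align}

By the Bernstein presentation (see~\cite{HKP10}), the Iwahori--Hecke algebra is equal to both $\mathcal H_0\mathcal A$ and $\mathcal A\mathcal H_0$. Here $\mathcal H_0$ is the finite Hecke algebra, which is stable under adjoints and acts on $\phi$ by a character, and $\mathcal A$ is the commutative algebra generated by the $\Theta_\mu$ and their inverses. On the finite-dimensional space $\pi_v^{I_v}$, the inverse of $\Theta_\mu$ is a polynomial in $\Theta_\mu$. So~\eqref{vanish} shows that the submodule generated by $Q(\Theta_\lambda)\phi$ is orthogonal to $\phi$. The module $\pi_v^{I_v}$ is irreducible, and therefore $Q(\Theta_\lambda)\phi=0$. Finally $\pi_v^{I_v}=\mathcal A\phi$, so $Q(\Theta_\lambda)=0$, and every eigenvalue of $\Theta_\lambda$ is one of the $z_j$.
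\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s4}

For case (i) we need the following result of~\cite{OA26}. For ${\rm PGL}_n$ it is due to L.~Lafforgue~\cite{La02}.

\begin{thm}
Let $G$ be a split, connected, adjoint, absolutely simple group over a global function field. A cuspidal automorphic representation of $G$ with one generic unramified local component is tempered at every unramified place.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}]
By the theorem just quoted, (i) implies (ii). Under (ii), Lemma~\ref{local} shows that $\pi_v$ is anti-tempered for every $v\notin S$, so it remains to count places. The Riemann hypothesis for curves implies~\cite[Corollary 5.2.10]{St09} that the number $N_d$ of places of degree $d$ satisfies
\begin{align*}
\Big|N_d-\frac{q^d}{d}\Big|\leq(2+7g)\frac{q^{d/2}}{d}.
\end{align*}
Let $d_0$ be the least integer such that $d_0\geq12$ and $q^{d_0/2}\geq4+14g+|S|$. For $d\geq d_0$ we have $q^{d/2}\geq4d$, and so
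\begin{align*}
N_d-|S|\geq\frac{q^d}{2d}-q^{d/2}\geq q^{d/2}.
\end{align*}
Moreover, $d_0$ is at most an absolute constant times $1+\log_q(1+g+|S|)$. Theorem~\ref{tech} now gives the stated estimate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By reduction theory~\cite{Ha69}, each set $\{x\in X\mid\iota(x)\leq u\}$ is compact. With $F$, $G$ and $S$ fixed, Theorem~\ref{main} shows that the mass of $|\phi_i|^2dx$ outside this set tends to zero as $u\to\infty$, uniformly in $i$. The sequence of measures is thus tight, and each of its weak-$*$ limits has total mass one.
\end{proof}

\end{document}
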